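\documentclass[10pt]{article}
\usepackage[totalwidth=15.0cm,totalheight=21.0cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{rrule}{Reduction Rule}
\newcommand{\LC}{\textsc{List Coloring}}
\newcommand{\CN}{\textsc{Chromatic Number}}
\newcommand{\SCov}{\textsc{Set Cover}}
\newcommand{\FF}{\mathbb F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\Gs}{\Gamma_{\rm sm}}
\newcommand{\Gl}{\Gamma_{\rm lg}}

\title{List Coloring Parameterized by Medium Color Classes,\\ and a Reduction to Set Cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gutin, Majumdar, Ordyniak and Wahlstr\"om (2019) solved \LC{} in time $O^*(2^k)$ on graphs
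with a clique modulator of size $k$. They named two obstacles to doing better: no
$O^*((2-\varepsilon)^n)$-time algorithm is known for \CN, and none is known for \SCov. Both
obstacles survive the recently announced refutations of the Exponential Time Hypothesis and
the Set Cover Conjecture. We prove that the first obstacle comes entirely from color classes
of intermediate size. Call a class \emph{medium} if it has more than $(\log n)^{1-o(1)}$
vertices and is not among the $2^{(\log n)^{1/5-o(1)}}$ largest classes. If some proper list
coloring has at most $m$ vertices in medium classes, then our randomized algorithm finds a
proper list coloring in time $O^*\big(\binom{n}{\lfloor m/2\rfloor}2^{o(n)}\big)$. This breaks
the $2^n$ barrier as soon as any constant fraction of the vertices lies outside medium classes.
We deduce that the two obstacles are comparable: an $O^*((2-\varepsilon)^n)$-time algorithm for
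\SCov{} yields an $O^*((2-\delta)^n)$-time algorithm for \LC{} and \CN{} on all graphs.
\end{abstract}

\section{Introduction}

In \LC{} we are given an $n$-vertex graph $G$ and a list $L(v)$ of colors for each vertex $v$,
and we look for a proper coloring $\varphi$ with $\varphi(v)\in L(v)$ for all $v$. The problem
contains \textsc{Pre-Coloring Extension} and the decision version of \CN. Bj\"orklund, Husfeldt
and Koivisto~\cite{BHK} solved all three in time $O^*(2^n)$. Whether the base 2 can be lowered
is the main open question about exact coloring algorithms.

Gutin et al.~\cite{GMOW} replaced $n$ in the exponent by the size of a clique modulator. They
observed that a smaller base in their result would give a smaller base for \CN, and also for
\SCov{} parameterized by the size of the universe. This raises the question of how these two
problems are related. A coloring is a cover by independent sets, but there are exponentially
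many of those, so a fast \SCov{} algorithm cannot be applied directly.

Faster coloring algorithms are known at the two ends of the range of class sizes. For a fixed
number $k$ of colors, Pratt~\cite{Pratt} and Zamir~\cite{Zamir26} obtained time
$O((2-\varepsilon_k)^n)$, following~\cite{Zamir21,Zamir23}. The subexponential SAT algorithms
announced by OpenAI~\cite{OpenAI} and Anthropic~\cite{Claude} improve this to $2^{o(n)}$, and
they allow $k$ to grow slowly. At the other end, Nederlof~\cite{Nederlof} handled $\gamma n$
colors in time $2^{(1-\Omega(\gamma^4))n}$, up to an additive error of one color. Koana, Kumabe
and Nederlof~\cite{KKN} solved \SCov{} in subexponential time for sets of size
$o(\sqrt{\log n})$, and Chen, Mao and Zhang~\cite{CMZ} did so for sets of size $o(\log n)$. This
refutes the Set Cover Conjecture of Cygan et al.~\cite{Cygan} and settles graphs with small
independence number. \SCov{} with larger sets, including the logarithmic-width conjecture
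of~\cite{KT}, remains open.

These subexponential algorithms need the whole solution to have a favorable shape. We show that
any constant fraction of it is enough to beat $2^n$. Put
\[
\lambda=\log n,\qquad \mu=\log\log n,\qquad s=\lfloor\lambda/\mu^7\rfloor,\qquad
\ell=\lfloor\lambda^{1/5}/\mu^2\rfloor,\qquad h=2^\ell-1 .
\]
In a coloring $\varphi$, the $h$ largest classes are \emph{large}, with ties broken arbitrarily.
Each remaining class is \emph{small} if it has at most $s$ vertices and \emph{medium} otherwise.
The \emph{medium weight} of $\varphi$ is the number of vertices in medium classes.

\begin{center}
\fbox{\begin{tabular}{@{}p{1.4cm}p{12.4cm}@{}}
\multicolumn{2}{@{}l}{\LC{} parameterized by the medium weight $m$}\\[2pt]
\emph{Input:} & A graph $G$, lists $L(v)$, and an integer $0\le m\le n$ such that $G$ has a proper
list coloring of medium weight at most $m$.\\
\emph{Problem:} & Find a proper list coloring of $G$.
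\end{tabular}}
\end{center}

Our main result, Theorem~\ref{thm:main} in Section~\ref{sec:alg}, solves this problem in
randomized time
\[
O^*\big(2^{H(m/2n)\,n+O(n/\log\log n)}\big),
\]
where $H$ is the binary entropy function. The bound is subexponential for $m=o(n)$, and its base
is below 2 whenever $m\le(1-\gamma)n$ for a constant $\gamma>0$. We do not break the $2^n$
barrier on all graphs: if nearly all vertices lie in medium classes, the bound is $2^{n+o(n)}$.

The algorithm divides the medium classes into two groups of about $m/2$ vertices each, and
tabulates what each group can color. The small and large classes must then fill the gap between
an entry of one table and an entry of the other. This is a three-way partitioning problem.
Bj\"orklund et al.~\cite{BCHKP} accelerated such problems under the asymptotic rank conjecture,
but the relevant tensor is now reported to have nearly maximal asymptotic rank
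(see~\cite[Section~1.3]{CMZ}). Our two tables are arbitrary, and we use only the structure of
the gap. We show that the matrix describing the gap is a sum of $2^{o(n)}$ Kronecker products of
small matrices. It can therefore be applied in time almost linear in the size of the tables.

In Section~\ref{sec:sparse} we make the small and the large classes sparse, using the container
lemmas of~\cite{KKN} and~\cite{KW}. In Section~\ref{sec:sep} we prove the decomposition. The proof
is a variant of the rational interpolation method of~\cite{OpenAI}, as summarized
in~\cite[Section~2.3]{CMZ}. Shared linear measurements and Taylor expansion at several nodes come
from that method, and the control of the degree by truncation comes from~\cite{CMZ}. Those papers
compute one sum, whereas we need a decomposition of a whole function that treats small and large
classes together. We prove it in full and use no SAT algorithm as a black box.

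In Section~\ref{sec:cons} we give consequences. A single class with $\gamma n$ vertices suffices
to lower the base. Nederlof's coloring result becomes exact, with a saving of order $\gamma^2$.
Finally, Theorem~\ref{thm:sc} shows that any improvement of the base for \SCov{} improves the
base for \LC{} on all graphs. We are not aware of an earlier reduction of this kind, even for
\CN. Open questions are collected in Section~\ref{sec:conc}.

\section{Preliminaries}

\subsection{Graphs and Colorings}

We write $V=V(G)$ and $T=\bigcup_vL(v)$. Logarithms are to base 2, and $O^*$ hides factors
polynomial in the input size. We assume that $n$ is sufficiently large. A quantity is
\emph{negligible} if it is $2^{O(n/\mu)}$.

A coloring has at most $n/s$ medium classes, and each has at most $n/h$ vertices. Its medium
weight equals the minimum, over all sets $\Gamma$ of at most $h$ colors, of the number of
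vertices in classes that have more than $s$ vertices and a color outside $\Gamma$. Hence moving
vertices to new singleton classes never increases the medium weight.

The following rule is a form of the crown rule used in~\cite{GMOW}.

\begin{rrule}\label{rr}
In the bipartite graph joining each $v\in V$ to the colors in $L(v)$, take a maximum matching $M$
and a minimum vertex cover $V_1\cup T_1$, where $V_1\subseteq V$ and $T_1\subseteq T$. Replace
the list of each $v\in V_1$ by the single color matched to $v$.
\end{rrule}

By K\"onig's theorem, the vertices of $V_1$ are matched to distinct colors outside $T_1$, while
all other lists are subsets of $T_1$. So any proper list coloring can be changed on $V_1$ to obey
the new lists, without increasing its medium weight. At most $|M|$ colors remain. From now on we
assume $|T|\le n$.

\subsection{Containers}

For a family $\cS$ of sets, $\cS_{\le a}$ consists of its members of size at most $a$.

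\begin{proposition}[{\cite[Lemma~3.1]{KKN}}]\label{prop:kkn}
Let $\cS\subseteq2^U$ be closed under subsets, let $a$ be a positive integer, and let $d\ge1$
satisfy $|\cS_{\le a}|<d^a$. Suppose that membership in $\cS_{\le a}$ can be tested in time
$\tau$. Then in time $\tau d^{2a}|U|^{O(1)}$ one can list fewer than $d^a$ subsets of $U$, each of
size less than $2ad$, such that every member of $\cS$ is contained in one of them.
\end{proposition}

\begin{proposition}[Kleitman and Winston~\cite{KW}]\label{prop:kw}
Given $V'\subseteq V$ and $\Delta\ge1$, one can list at most $\binom{n}{\le n/\Delta}$ subsets of
$V'$, in polynomial time per subset, such that each induces maximum degree at most $\Delta$ and
every independent subset of $V'$ is contained in one of them.
\end{proposition}
\begin{proof}
For a set $I$, start with $B=V'$. While $G[B]$ has a vertex of degree above $\Delta$, take the
first such vertex $v$. If $v\in I$, mark $v$ and delete its neighbors from $B$; otherwise delete
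$v$. At most $n/\Delta$ vertices are marked, and an independent $I\subseteq V'$ stays inside $B$.
The run is unchanged if $I$ is replaced by the set of marked vertices. So it suffices to run the
procedure for all sets of size at most $n/\Delta$.
\end{proof}

\subsection{Algebraic Tools}

We work in a field $\FF$ of characteristic two with $n^4\le|\FF|\le2n^4$. By the Schwartz--Zippel
lemma, a nonzero polynomial of degree $n$ vanishes at a random point with probability at most
$n/|\FF|$. We also use Hermite interpolation: if $t_0,\dots,t_J\in\FF$ are distinct and
$\deg\Psi<J(q+1)$, then
\begin{equation}\label{eq:hermite}
\Psi(t_0)=\sum_{j=1}^J\sum_{i=0}^q e_{j,i}\,[\tau^i]\,\Psi(t_j+\tau).
\end{equation}
The constants $e_{j,i}$ do not depend on $\Psi$ and can be found by linear algebra. This follows
from the Chinese remainder theorem, in any characteristic.

\begin{proposition}[Yates~\cite{Yates}]\label{prop:yates}
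If $K_1,\dots,K_r$ are square matrices of orders $n_1,\dots,n_r$, then a vector can be multiplied
by $K_1\otimes\dots\otimes K_r$ with $O(\prod_gn_g\cdot\sum_gn_g)$ field operations.
\end{proposition}

\section{Sparsifying the Small and Large Classes}\label{sec:sparse}

\subsection{Frames}

An \emph{item} is a set $S\cup\{c\}$, where $c\in T$ and $S$ is a nonempty independent set of at
most $s$ vertices whose lists contain $c$. A \emph{packing} is a family of pairwise disjoint
items. Put $d=(6\mu^2)^{s+1}$, and note that $\log d=O(\lambda/\mu^6)$. A \emph{frame} consists of:
\begin{itemize}
\item a partition $T=\Gamma_1\cup\Gamma_2\cup\Gs\cup\Gl$ with $|\Gl|\le h$;
\item a set $\cI$ of items with colors in $\Gs$, such that each vertex and each color lies in at
most $d\lambda^3$ of them;
\item for each $c\in\Gl$, a set $B_c\subseteq\{v: c\in L(v)\}$ inducing maximum degree at most
$h\lambda^2$.
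\end{itemize}
A proper list coloring \emph{fits} the frame if the following three conditions hold. Each nonempty
class $S$ of a color $c\in\Gs$ satisfies $S\cup\{c\}\in\cI$. The class of each $c\in\Gl$ lies in
$B_c$. For $i=1,2$, the colors of $\Gamma_i$ have classes of size at most $n/h$, and together they
are used on at most $m/2+n/\lambda$ vertices.

\begin{lemma}\label{lem:frames}
In negligible time one can list frames with the following property. If $G$ has a proper list
coloring of medium weight at most $m$, then some proper list coloring fits one of the frames.
\end{lemma}
\begin{proof}
We begin with the canonical-solution argument of~\cite{KKN,CMZ}. There are $2^{O(\lambda^2)}$
items. Give the $i$th item weight $2^i$. Call a packing \emph{canonical} if it is the lightest
packing with its union, and let $\cS$ be the family of canonical packings. This family is closed
under subsets, because a subpacking can be exchanged for any packing with the same union.

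Let $a=\lceil n/(s\mu^2)\rceil$ and $j=(s+1)a$, so that $n/\mu^2\le j=O(n/\mu^2)$. A member of
$\cS_{\le a}$ is determined by its union, which is a subset of $V\cup T$ of size at most $j$. Thus
$|\cS_{\le a}|\le(2en/j)^j<d^a$, and $d^a$ is negligible. Membership in $\cS_{\le a}$ is tested in
negligible time by dynamic programming over the subsets of the union. So
Proposition~\ref{prop:kkn} lists, in negligible time, containers with at most $nd$ items each.

Let $\varphi$ have medium weight at most $m$. Its small classes form a packing. Replace it by the
canonical packing with the same union. The coloring remains a proper list coloring, and the new
packing lies in some container. Call a vertex or color \emph{heavy} if it lies in more than
$d\lambda^3$ items of that container. An item has at most $\lambda$ elements, so there are at most
$n/\lambda^2$ heavy vertices and colors. Hence at most $n/\lambda^2$ items of the packing have a
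heavy element, and they contain at most $n/\lambda$ vertices.

Consider the classes of these items together with the medium classes. There are at most $2n/s$ of
them, each has at most $n/h$ vertices, and their total size is at most $m+n/\lambda$. As
$h\ge2\lambda$, they can be divided greedily into two groups with at most $m/2+n/\lambda$ vertices
each. Let $\Gamma_1$ and $\Gamma_2$ be the colors of the two groups, $\Gl$ the colors of the large
classes, and $\Gs$ the remaining colors. Let $\cI$ consist of the items of the container that have
a color in $\Gs$ and no heavy element. For $c\in\Gl$, take $B_c$ to be a set containing the class
of $c$, listed by Proposition~\ref{prop:kw} with $V'=\{v:c\in L(v)\}$ and $\Delta=h\lambda^2$. The
coloring fits this frame.

The algorithm tries all containers, all $\Gamma_1,\Gamma_2$ of size at most $2n/s$, all $\Gl$ of
size at most $h$, and all choices of the sets $B_c$. The last of these contributes a factor of at
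most $\binom{n}{\le n/(h\lambda^2)}^h=2^{O(n/\lambda)}$. The other factors are negligible as well.
\end{proof}

\subsection{A Polynomial for the Large Classes}

Fix a frame, and identify the colors of $\Gl$ with distinct nonzero vectors in $\{0,1\}^\ell$. Give
each vertex $v$ a vector $y_v\in\{0,1\}^\ell$ of variables, where $y_v=0$ means that $v$ has no
color from $\Gl$. Let $G'$ be the union of the graphs $G[B_c]$. It has maximum degree at most
$h^2\lambda^2$. An edge $uv$ of $G'$ is a \emph{conflict} of $y$ if $y_u=y_v\ne0$. Over $\FF_2$,
the indicator of this event is
\[
\delta_{uv}(y)=\Big(1+\prod_{i=1}^\ell(1+y_{u,i})\Big)\prod_{i=1}^\ell(1+y_{u,i}+y_{v,i}).
\]
Testing the edges one by one would give a polynomial of too high a degree. Following
Razborov~\cite{Razborov}, we test random parities instead, and we keep them sparse. Choose sets
$R_1,\dots,R_{2n\ell}\subseteq E(G')$ by putting each edge in each set independently with
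probability $p=4\lambda/(n\ell)$. Define
\[
Q_j(y)=1+\sum_{e\in R_j}\delta_e(y),\qquad Q=\prod_{j=1}^{2n\ell}Q_j .
\]
The degrees of the $Q_j$ sum to at most $4n\ell^2$, and $Q(y)=1$ if $y$ has no conflict.

\begin{lemma}\label{lem:checks}
With probability $1-o(1)$ the following hold. We have $Q(y)=0$ for every Boolean $y$ that has a
conflict. Each $Q_j$ involves at most $\Delta_2=48h^2\lambda^3$ vertices, and each vertex is
involved in at most $\Delta_2$ of the $Q_j$.
\end{lemma}
\begin{proof}
A fixed set of $w\ge1$ edges meets $R_j$ in an even number of edges with probability
$(1+(1-2p)^w)/2\le(1+e^{-2pw})/2$.

If $pw\ge1$, this is less than $2^{-3/4}$. So each of the at most $2^{n\ell}$ assignments with at
least $1/p$ conflicts has $Q(y)=1$ with probability at most $2^{-3n\ell/2}$. If $pw<1$, the
probability is at most $1-0.43pw$. Then all $2n\ell$ intersections are even with probability at
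most $e^{-3.44\lambda w}\le n^{-3w}$, and there are at most $n^{2w}$ sets of $w$ edges. A union
bound over both cases gives the first claim.

The expected size of $R_j$ is at most $2h^2\lambda^3$, and each edge lies in $8\lambda$ sets in
expectation. By Chernoff's bound, with probability $1-o(1)$ none of these counts exceeds six times
the stated value. This gives the second claim.
\end{proof}

\section{A Product Decomposition}\label{sec:sep}

Each vertex $v$ now has a Boolean variable $x_v$ in addition to $y_v$. In this section we consider
two families of polynomials over $\FF$, called \emph{factors}. Each family has polynomially many
members, given by formulas of polynomial size. Family 1 consists of polynomials $P_c(x)$, and
family 2 of polynomials $Q_j(y)$. In family $i$, each factor involves at most $\Delta_i$ vertices
and each vertex is involved in at most $\Delta_i$ factors. We assume that
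\begin{equation}\label{eq:assume}
\log\Delta_1=O(\lambda/\mu^6),\qquad \log\Delta_2=O(\ell),\qquad \sum_j\deg Q_j\le4n\ell^2 .
\end{equation}
Let $Q=\prod_jQ_j$, and let $P^{(u)}$ be the homogeneous part of degree $u$ of $\prod_cP_c$. Our
goal is to write $P^{(u)}(x)Q(y)$ as a short sum of products of functions of few vertices.

\subsection{Labels}

Put
\[
b=\lceil\mu\rceil,\qquad r=2^b,\qquad J=\lfloor\lambda/(7b)\rfloor,\qquad \kappa=Jb,\qquad
N=2^\kappa .
\]
Then $\lambda\le r\le2\lambda$ and $N\le n^{1/7}$. A \emph{labeling} $\pi$ assigns a vector of
$\FF_2^\kappa$ to each vertex and each factor. Let $V_\alpha$ be the set of vertices with label
$\alpha$. An \emph{incidence} is a pair $(f,v)$ such that the factor $f$ involves the vertex $v$.
The labeling is \emph{good} if
\begin{itemize}
\item $|V_\alpha|\le(1+1/\lambda)n/N$ for all $\alpha$, and
\item for $i=1,2$ and all $\alpha,\beta$, at most $2n\Delta_i/N^2$ incidences $(f,v)$ of family $i$
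have $\pi(f)=\alpha$ and $\pi(v)=\beta$.
\end{itemize}

\begin{lemma}\label{lem:labels}
A uniformly random labeling is good with probability $1-o(1)$. Moreover, for a fixed $X\subseteq V$,
with probability $1-o(1)$ we have $|X\cap V_\alpha|\le(|X|+n/\lambda)/N$ for all $\alpha$.
\end{lemma}
\begin{proof}
The variance of $|X\cap V_\alpha|$ is at most $n/N$. By Chebyshev's inequality and a union bound,
the second claim fails with probability at most $\lambda^2N^2/n$. The case $X=V$ is the first
condition of goodness.

Family $i$ has at most $n\Delta_i$ incidences, and each shares its factor or its vertex with at
most $2\Delta_i$ incidences. So the count in the second condition has mean at most $n\Delta_i/N^2$
and variance at most $2n\Delta_i^2$. It is too large with probability at most $2N^4/n$, and there
are $2N^2$ counts. Since $N^6\le n^{6/7}$, the lemma follows.
\end{proof}

Divide the $\kappa$ coordinates into $J$ blocks of length $b$. For $j\in\{1,\dots,J\}$, the value
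of the label on block $j$ divides the vertices and factors into $r$ \emph{groups}. We call the
resulting partition $(V^g)_g$ of $V$ the \emph{$j$th partition}. In a good labeling, each $V^g$ is
a union of sets $V_\alpha$ and has at most $2n/\lambda$ vertices.

\subsection{Translation Matrices}

Fix distinct $t_0,\dots,t_J\in\FF$. For $\theta\in\FF_2^\kappa$, let $\Pi_\theta$ be the $N\times N$
permutation matrix whose entry $(\alpha,\beta)$ is 1 exactly when $\alpha+\beta=\theta$. The rank
bound in the next lemma is the argument of Croot, Lev and Pach~\cite{CLP}, as used for matrix
rigidity by Dvir and Edelman~\cite{DE}.

\begin{lemma}\label{lem:translate}
For every $\theta$ and every integer $w\ge1$, one can compute in polynomial time a matrix $E$ over
$\FF_2$ and a matrix $M(t)$ over $\FF[t]$ such that:
\begin{enumerate}
\item $M(t_0)+E=\Pi_\theta$;
\item $E$ has rank at most $2Ne^{-w^2/(2\kappa)}$;
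\item the entries of $M(t)$ have degree at most $w$, and entry $(\alpha,\beta)$ is divisible by
$t-t_j$ whenever $\alpha$ and $\beta$ differ on block $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Identify vectors with their supports. For a set $S$ of coordinates, let
$Y_S=\prod_{i\in S}(I+\Pi_{\{i\}})$. In characteristic two,
$\Pi_\theta=\prod_{i\in\theta}(I+Y_{\{i\}})=\sum_{S\subseteq\theta}Y_S$. Entry $(\alpha,\beta)$ of
$Y_S$ is 1 exactly when $\alpha+\beta\subseteq S$, so it equals
$\prod_{i\notin S}(1+\alpha_i+\beta_i)$. Let $j(i)$ be the block containing coordinate $i$, and put
\[
M(t)=\sum_{S\subseteq\theta,\ |S|\le w}Y_S\prod_{i\in S}\frac{t-t_{j(i)}}{t_0-t_{j(i)}},
\qquad E=\sum_{S\subseteq\theta,\ |S|>w}Y_S .
\]
Properties 1 and 3 are immediate. The entries of $E$ are given by a multilinear polynomial of
degree less than $\kappa-w$ in $(\alpha,\beta)$. Each of its monomials has degree less than
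$(\kappa-w)/2$ in $\alpha$ or in $\beta$. Collecting the monomials by this low-degree part gives
$\operatorname{rank}E\le2\sum_{i<(\kappa-w)/2}\binom\kappa i$. Hoeffding's inequality now gives
Property 2.
\end{proof}

\subsection{Separating the Groups}

\begin{lemma}\label{lem:sep}
Given a good labeling and $0\le u\le n$, one can compute in negligible time an identity
\[
P^{(u)}(x)\,Q(y)=\sum\ \prod_g f_g(x_{V^g},y_{V^g}),
\]
valid for all Boolean $x$ and $y$. The sum has a negligible number of terms. Each term uses one of
the $J$ partitions, and its functions $f_g$ are given by tables of values.
\end{lemma}
\begin{proof}
Write $\xi=(x,y)$. There are at most $n\lambda$ variables, and a table for one group has negligible
size. For $i=1,2$, let $w_i=\lceil\sqrt{2\kappa\ln(\Delta_i\lambda^4)}\,\rceil$.
By~\eqref{eq:assume}, $w_1=O(\lambda/\mu^3)$ and $w_2=O(\sqrt{\lambda\ell})$.

\emph{Batches.} For each $i$ and $\theta$, consider the incidences $(f,v)$ of family $i$ with
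$\pi(f)+\pi(v)=\theta$. Since the labeling is good, they can be divided into at most
$2n\Delta_i/N^2$ batches, each containing at most one incidence per vertex label.

A batch of family 1 defines a vector $\eta$ indexed by the labels: $\eta_\beta=x_v$ if the batch has
an incidence with a vertex $v$ of label $\beta$, and $\eta_\beta=0$ otherwise. A batch of family 2
defines $\ell$ such vectors, one for each coordinate of $y_v$. For an incidence $(f,v)$ in the
batch, the corresponding input of $f$ is
\[
\eta_{\pi(v)}=(\Pi_\theta\eta)_{\pi(f)}=(M(t_0)\eta+E\eta)_{\pi(f)},
\]
where $M$ and $E$ come from Lemma~\ref{lem:translate} with $w=w_i$.

\emph{Measurements.} Each vector $E\eta$ is determined by at most $2N/(\Delta_i\lambda^4)$ linear
forms in $\xi$ over $\FF_2$. Family $i$ has at most $2n\Delta_i/N$ batches. So all the vectors
$E\eta$ are determined by the value of one $\FF_2$-linear map $\sigma(\xi)$ with at most
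$8n\ell/\lambda^4\le n/\lambda^3$ output bits.

Fix a possible value $\sigma_0$ of this map. In every factor $f$, replace each input by
$(M(t)\eta)_{\pi(f)}$ plus the constant that $\sigma_0$ prescribes for $(E\eta)_{\pi(f)}$. In
family 1, also multiply each input by a new variable $\zeta$. Let $\Psi_{\sigma_0}(t,\xi)$ be the
coefficient of $\zeta^u$ in the product of all the modified factors. For Boolean $\xi$ we have
\begin{equation}\label{eq:sigma}
P^{(u)}(x)\,Q(y)=\sum_{\sigma_0}[\sigma(\xi)=\sigma_0]\ \Psi_{\sigma_0}(t_0,\xi),
\end{equation}
where the bracket is the indicator of the condition inside it.

\emph{Interpolation.} The degree of $\Psi_{\sigma_0}$ in $t$ is at most
\[
uw_1+4n\ell^2w_2=O\big(n\lambda/\mu^3+n\ell^{5/2}\sqrt\lambda\big)=O(n\lambda/\mu^3).
\]
Since $J=\Theta(\lambda/\mu)$, this is less than $J(q+1)$ for a suitable $q=\Theta(n/\mu^2)$.
By~\eqref{eq:hermite} and~\eqref{eq:sigma}, it remains to decompose
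\begin{equation}\label{eq:piece}
[\sigma(\xi)=\sigma_0]\cdot[\tau^i]\,\Psi_{\sigma_0}(t_j+\tau,\xi)
\end{equation}
for each $\sigma_0$, each $j$ and each $i\le q$. We do so along the $j$th partition.

\emph{Separation.} Let $\xi^g$ denote the variables of $V^g$, and let $F_g$ be the product of the
modified factors in group $g$ at $t=t_j+\tau$. By Property 3 of Lemma~\ref{lem:translate}, a variable
outside $\xi^g$ occurs in an input of these factors only with a coefficient divisible by $\tau$.
Hence
\[
F_g=\sum_\rho\rho\cdot F_{g,\rho}(\tau,\zeta,\xi^g),
\]
where $\rho$ ranges over monomials in the variables outside $\xi^g$, and $\tau^{\deg\rho}$ divides
$F_{g,\rho}$. Modulo $\tau^{q+1}$, the product $\prod_gF_g$ is therefore a sum over tuples
$(\rho_g)_g$ of total degree at most $q$. The number of these tuples is at most
\[
\binom{rn\lambda+q}{q}=2^{O(q\mu)},
\]
which is negligible. For each tuple, the monomial $\prod_g\rho_g$ is a product of one monomial in
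each $\xi^g$. To extract the coefficient of $\tau^i\zeta^u$, we sum over the at most $(n+1)^{2r}$
ways of distributing the two exponents among the groups.

Finally, linearity gives $\sigma(\xi)=\sum_g\sigma(\xi^g)$, where $\xi^g$ is padded with zeros. So
the indicator in~\eqref{eq:piece} is a sum of at most $2^{rn/\lambda^3}$ products of the form
$\prod_g[\sigma(\xi^g)=\sigma_g]$. Multiplying out, we obtain a negligible number of terms of the
required form.

To fill in the tables, fix Boolean values for $\xi^g$ and evaluate the formulas of the factors in
group $g$ modulo $\tau^{q+1}$ and $\zeta^{u+1}$. All intermediate results have degree at most $q$ in
the variables outside $\xi^g$. They thus have negligible size, and the computation takes negligible
time.
\end{proof}

\section{The Algorithm}\label{sec:alg}

Fix a frame and a polynomial $Q$ that satisfies the bounds involving $\Delta_2$ in
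Lemma~\ref{lem:checks}. Introduce a variable $z_{v,c}$ for each vertex $v$ and color $c\in L(v)$.
The \emph{monomial} of a partial coloring $\varphi$ is $\prod_vz_{v,\varphi(v)}$, taken over the
colored vertices. For $c\in\Gs$, put
\[
P_c(x)=1+\sum_{S\cup\{c\}\in\cI}\ \prod_{v\in S}z_{v,c}\,x_v .
\]
Once field elements are substituted for the $z_{v,c}$, the families $(P_c)$ and $(Q_j)$ satisfy the
assumptions of Section~\ref{sec:sep}, with $\Delta_1=d\lambda^4$. Fix a good labeling for them.

\subsection{The Gap}

For $W\subseteq V$, consider all pairs consisting of a packing contained in $\cI$ and a Boolean
assignment $y$ such that:
\begin{itemize}
\item $W$ is the disjoint union of the vertex set of the packing and the set $\{v:y_v\neq0\}$;
\item each nonzero $y_v$ is a color $c\in\Gl$ with $v\in B_c$;
\item $Q(y)=1$.
\end{itemize}
Each pair assigns a color to every vertex of $W$. Let $C(W)$ be the sum of the monomials of these
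assignments.

\begin{lemma}\label{lem:gap}
Given values for the $z_{v,c}$, one can compute in negligible time an identity
\[
C(W)=\sum\ \prod_g\psi_g(W\cap V^g),
\]
valid for all $W\subseteq V$, with a negligible number of terms. Each term uses one of the $J$
partitions, and its functions $\psi_g$ are given by tables.
\end{lemma}
\begin{proof}
Let $U\subseteq V$ and $u=|U|$, and write $\mathbf 1_{U'}$ for the indicator vector of $U'$. In
characteristic two, summing a monomial in $x$ over the points $\mathbf 1_{U'}$ with $U'\subseteq U$
gives 1 if its set of variables is exactly $\{x_v:v\in U\}$, and 0 otherwise. The only such monomial
of degree $u$ is $\prod_{v\in U}x_v$. Hence $\sum_{U'\subseteq U}P^{(u)}(\mathbf 1_{U'})$ is the sum
of the monomials of the packings in $\cI$ with vertex set $U$.

Put $\omega_v(y_v)=z_{v,c}$ if $y_v$ is a color $c\in\Gl$ with $v\in B_c$, and $\omega_v(y_v)=0$
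otherwise. Then
\[
C(W)=\sum_{U,\,y}\ \sum_{U'\subseteq U}P^{(|U|)}(\mathbf 1_{U'})\,Q(y)\prod_{v:\,y_v\ne0}\omega_v(y_v),
\]
where the outer sum is over the $U$ and $y$ for which $U$ and $\{v:y_v\ne0\}$ partition $W$.

Split this sum according to $u=|U|$, and insert the identity of Lemma~\ref{lem:sep}. For each
resulting term, split further according to the sizes $|U\cap V^g|$, which adds a factor of at most
$(n+1)^r$. Now every condition and every factor concerns a single group. So each term is a product
of one sum per group, and each of these sums can be tabulated by brute force in negligible time.
\end{proof}

\subsection{Joining the Two Tables}

Call $X\subseteq V$ \emph{balanced} if $|X\cap V_\alpha|\le(m/2+2n/\lambda)/N$ for all $\alpha$, and
let $\cB$ be the family of balanced sets. This family is closed under subsets. We apply the usual
entropy bound to each $V_\alpha$, regarded as a subset of a set of size $(1+1/\lambda)n/N$. Since
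$H(\min\{1/2,m/2n+2/\lambda\})\le H(m/2n)+H(2/\lambda)$, we obtain
\begin{equation}\label{eq:B}
|\cB|\le2^{H(m/2n)\,n+O(n\mu/\lambda)} .
\end{equation}
For $i=1,2$ and $X\in\cB$, let $A_i(X)$ be the sum of the monomials of the proper list colorings of
$G[X]$ that use only colors of $\Gamma_i$ and have classes of size at most $n/h$. Define
\[
Z=\sum_{\substack{X_1,X_2\in\cB\\ X_1\cap X_2=\emptyset}}
A_1(X_1)\,A_2(X_2)\,C\big(V\setminus(X_1\cup X_2)\big).
\]

\begin{lemma}\label{lem:eval}
The polynomial $Z$ can be evaluated at any point in time $|\cB|\cdot2^{O(n/\mu)}$.
\end{lemma}
\begin{proof}
We compute the tables $A_1$ and $A_2$ by dynamic programming over $\cB$, adding one color at a time.
Each step tries at most $\binom{n}{\le n/h}$ classes per entry, which is a negligible number.

Consider one term $\prod_g\psi_g$ from Lemma~\ref{lem:gap}. Each $V^g$ is a union of sets
$V_\alpha$. So $\cB$ is the Cartesian product of the families $\cB^g$ of balanced subsets of $V^g$.
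For $X,X'\in\cB^g$, put
\[
K_g[X,X']=\begin{cases}\psi_g\big(V^g\setminus(X\cup X')\big)&\text{if }X\cap X'=\emptyset,\\
0&\text{otherwise.}\end{cases}
\]
The contribution of the term to $Z$ is $A_1^{\mathsf T}\big(\bigotimes_gK_g\big)A_2$. Each $K_g$ has
order at most $2^{2n/\lambda}$. By Proposition~\ref{prop:yates}, the contribution can be computed
with $O(|\cB|\,r\,2^{2n/\lambda})$ operations. Summing over the terms proves the lemma.
\end{proof}

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given an instance of \LC{} on $n$ vertices and an integer
$0\le m\le n$, runs in time
\[
O^*\big(2^{H(m/2n)\,n+O(n/\log\log n)}\big)
\]
and either returns a proper list coloring or reports failure. If the instance has a proper list
coloring of medium weight at most $m$, then it returns a coloring with probability at least $2/3$.
\end{theorem}
\begin{proof}
Apply Reduction Rule~\ref{rr} and list the frames of Lemma~\ref{lem:frames}. For each frame, choose
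$Q$ and the labeling at random. Skip the frame if the bounds involving $\Delta_2$ fail or the
labeling is not good. Otherwise go through the at most $n^2$ variables $z_{v,c}$. Set the current
variable to zero permanently if $Z$ is still nonzero afterwards, as tested by one random evaluation.
If the remaining variables describe a proper list coloring, return it. The running time follows
from~\eqref{eq:B} and Lemma~\ref{lem:eval}. Every returned coloring has been checked.

Suppose that a coloring of medium weight at most $m$ exists. Then some coloring $\varphi$ fits one
of the frames, and we consider that frame. By Lemmas~\ref{lem:checks} and~\ref{lem:labels}, with
probability $1-o(1)$ the frame is not skipped, $Q$ vanishes on all assignments with a conflict, and
both sets $\varphi^{-1}(\Gamma_i)$ are balanced.

Assume that these events occur. Two adjacent vertices that receive the same color $c\in\Gl$ both lie
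in $B_c$, so they form a conflict. Hence every monomial in the expansion of $Z$ is the monomial of a
proper list coloring of $G$. A coloring determines $X_1$, $X_2$, the packing and $y$, because the four
sets of colors in the frame are disjoint. So no two monomials cancel. The monomial of $\varphi$
occurs, and thus $Z\ne0$.

All tests are correct with probability at least $1-n^3/|\FF|=1-o(1)$. In that case $Z$ remains
nonzero, and every variable that is kept divides all remaining monomials. These monomials are
multilinear, so exactly one remains. The kept variables describe its coloring.
\end{proof}

\section{Consequences}\label{sec:cons}

\subsection{Fixed Savings}

If there are at most $h$ colors, or $G$ has no independent set with more than $s$ vertices, then
every proper coloring has medium weight 0. Theorem~\ref{thm:main} then solves \LC{} in time
$O^*(2^{O(n/\log\log n)})$. These pure cases are close to the results quoted in the introduction;
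indeed, the range of set sizes in~\cite{CMZ} is slightly larger than $s$. The next statement allows
most of the coloring to be arbitrary.

\begin{corollary}\label{cor:fixed}
Let $0<\gamma<1$ be fixed. A proper list coloring can be found in randomized time
$O^*\big(2^{(1-\gamma^2/(2\ln2)+o(1))n}\big)$ if there is one that satisfies any of the following
conditions:
\begin{enumerate}
\item it has a class with at least $\gamma n$ vertices;
\item it uses at most $h$ colors on some set of at least $\gamma n$ vertices;
\item it has at least $\gamma n$ vertices in classes of size at most $s$;
\item it uses at least $\gamma n$ colors.
\end{enumerate}
In particular, for $k\ge\gamma n$ one can decide whether $\chi(G)\le k$ within this time.
\end{corollary}
\begin{proof}
In the first three cases the medium weight is at most $(1-\gamma)n$. In the fourth, at least
$\gamma n-n/s$ nonempty classes are not medium, so the medium weight is at most $(1-\gamma+1/s)n$.
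Now apply Theorem~\ref{thm:main} and the inequality $H((1-\gamma)/2)\le1-\gamma^2/(2\ln2)$. For the
last claim, note that a graph with $\chi(G)\le k\le n$ has a proper coloring with exactly $k$ nonempty
classes.
\end{proof}

\subsection{Reduction to Set Cover}

\begin{center}
\fbox{\begin{tabular}{@{}p{1.4cm}p{12.4cm}@{}}
\multicolumn{2}{@{}l}{\SCov{} parameterized by $|U|$}\\[2pt]
\emph{Input:} & A set $U$, a family $\cF$ of subsets of $U$, and an integer $k$.\\
\emph{Problem:} & Is $U$ the union of at most $k$ members of $\cF$?
\end{tabular}}
\end{center}

\begin{theorem}\label{thm:sc}
For every $\varepsilon>0$ there is a $\delta>0$ with the following property. If \SCov{} has a
bounded-error algorithm running in time $2^{(1-\varepsilon)|U|}(|U|+|\cF|)^{O(1)}$, then \LC,
\textsc{Pre-Coloring Extension} and \CN{} have bounded-error algorithms running in time
$O^*(2^{(1-\delta)n})$.
\end{theorem}
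\begin{proof}
It suffices to treat \LC, and we may assume $\varepsilon\le1/2$. Choose $0<\gamma<1/2$ with
$H(\gamma)\le\varepsilon/2$, and put $\delta=\gamma^2/2$. Apply Reduction Rule~\ref{rr}. Then run the
algorithm of Theorem~\ref{thm:main} with $m=\lfloor(1-\gamma)n\rfloor$, and accept if it returns a
coloring. This takes time $O^*(2^{(1-\gamma^2/(2\ln2)+o(1))n})$.

Next, go through all $W\subseteq V$ with $|W|\le\gamma n$ and all $\Gamma\subseteq T$ with
$|\Gamma|\le n/s$. Accept if, for some pair, both of the following tests succeed.
\begin{enumerate}
\item The graph $G[W]$ has a proper list coloring that avoids $\Gamma$. This is decided in time
$O^*(2^{\gamma n})$ by~\cite{BHK}.
\item The set $U=(V\setminus W)\cup\Gamma$ can be covered by $|\Gamma|$ members of the family $\cF$.
Here $\cF$ consists of the sets $S\cup\{c\}$ where $c\in\Gamma$ and $S\subseteq V\setminus W$ is an
independent set of at most $n/h$ vertices whose lists contain $c$.
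\end{enumerate}
We repeat each call of the \SCov{} algorithm $O(n)$ times and take the majority. Then all answers are
correct with probability $1-o(1)$.

A cover in the second test uses each color of $\Gamma$ in exactly one set. It therefore gives a proper
list coloring of $G-W$ with colors from $\Gamma$. So if both tests succeed, $G$ is list colorable.
Conversely, let $\varphi$ be a proper list coloring. If its medium weight is at most $(1-\gamma)n$,
the first stage accepts with probability at least $2/3$. Otherwise both tests succeed when $W$ is the
set of vertices outside medium classes and $\Gamma$ is the set of colors of the medium classes.

There are at most $2^{H(\gamma)n+o(n)}$ pairs $(W,\Gamma)$. In each, $|U|\le n+n/s$ and
$|\cF|=2^{o(n)}$. As $\gamma\le1-\varepsilon$, the second stage takes time
$2^{(1-\varepsilon/2+o(1))n}$. Finally, $\delta$ is smaller than both $\gamma^2/(2\ln2)$ and
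$\varepsilon/2$.
\end{proof}

\section{Conclusions}\label{sec:conc}

Up to a subexponential factor, \LC{} costs no more than listing the vertex sets of half the medium
weight. Consequently the $2^n$ barrier for coloring can hold only on instances where almost every
vertex must lie in a medium class, and only if the same barrier holds for \SCov. Of the two obstacles
named in~\cite{GMOW}, the hardness of \CN{} thus implies the hardness of \SCov.

The central question remains open: can \CN{} be solved in time $O((2-\varepsilon)^n)$ on all graphs?
Our method would give this if a constant fraction of the medium classes had a decomposition as in
Lemma~\ref{lem:gap}. Natural first steps are classes of size $C\log n$ for every constant $C$, and
colorings with $n^{o(1)}$ colors. We also do not know whether the algorithm can be derandomized, or
whether Theorem~\ref{thm:sc} extends to the clique modulator parameter. Such an extension, together
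with the reduction in~\cite{GMOW}, would show that the base 2 can be lowered for \textsc{List Coloring
Clique Modulator} if and only if it can be lowered for \SCov.

\end{document}
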